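\documentclass[a4paper,11pt,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Def}{\mathcal{D}}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
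\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Heat kernel embedding and Nash's theorem for $\RCD$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $\RCD(K,N)$ space is isometric to a closed subset of $\R^{2n+1}$ with its induced length metric, where $n=\lfloor N\rfloor$, and that it has a length preserving map into $\R^n$. Neither compactness nor non-collapsing is assumed, so the result covers all Ricci limit spaces and all finite dimensional Alexandrov spaces. Such an embedding characterizes $\RCD(K,N)$ spaces among $\CD(K,N)$ spaces. The proof replaces the Riemannian metric by its pull-back under the square root of the heat kernel, and then pushes the image into an $n$-dimensional polyhedron.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Main results}\label{sub:main}

Nash proved in \cite{Nash} that every Riemannian $n$-manifold has a $C^1$ embedding into $\R^{2n+1}$ which preserves the lengths of curves. Gromov \cite[2.4.11]{Gromov} showed that $\R^n$ is enough for a length preserving Lipschitz map. Our main result extends both statements to spaces with a synthetic lower Ricci curvature bound.

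The $\RCD(K,N)$ spaces \cite{AGS14,Gigli15,EKS} are the metric measure spaces which satisfy the curvature-dimension condition $\CD(K,N)$ of Lott-Villani and Sturm \cite{LV,Sturm} and whose Sobolev space $H^{1,2}$ is a Hilbert space. They include Ricci limit spaces and finite dimensional Alexandrov spaces with curvature bounded below \cite{PetCD,ZZ}. Each of them carries a Riemannian metric $g$, but $g$ is defined only almost everywhere. The singular set can be dense, and $g$ gives no direct information on curves running inside it.

We use the following two notions for a continuous map $F$ from a length space $(X,\dist)$ to $\R^q$. Here $\ell\in[0,\infty]$ denotes length, and an \textit{$\eta$-chain} is a finite sequence $x_0,\dots,x_l$ with $\dist(x_{i-1},x_i)\le\eta$ for all $i$.
\begin{itemize}
\item $F$ is \textit{length preserving} if $\ell(F\circ\gamma)=\ell(\gamma)$ for every continuous curve $\gamma$ in $X$.
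\item $F$ is an \textit{intrinsic isometry} (Petrunin \cite{Pet}) if for all $x,y\in X$
\begin{equation}\label{eq:intr}
\dist(x,y)=\lim_{\eta\to0^+}\ \inf\Big\{\sum_i|F(x_i)-F(x_{i-1})| : (x_i)\text{ is an $\eta$-chain from $x$ to $y$}\Big\}.
\end{equation}
\end{itemize}
An intrinsic isometry is $1$-Lipschitz and length preserving. By an \textit{isometric embedding} we mean a proper, injective, length preserving map. It identifies $X$ with a closed subset of $\R^q$ carrying the induced length metric.

\begin{question}\label{q}
Does every $\RCD(K,N)$ space with $N<\infty$ have an isometric embedding into a Euclidean space?
\end{question}

As far as I know, this was open even for compact Alexandrov spaces and for non-collapsed Ricci limit spaces. Outside Riemannian manifolds, Nash's theorem is known for Euclidean polyhedra \cite{Zalgaller,Krat,Akopyan,Min1} and for sub-Riemannian manifolds \cite{LeDonne}. It fails for non-Euclidean normed spaces \cite{Pet,LeDonne}. Petrunin \cite{Pet} proved that a compact metric space has an intrinsic isometry into $\R^n$ if and only if it is an inverse limit of Euclidean polyhedra of dimension at most $n$, with $1$-Lipschitz bonding maps. Minemyer \cite{Min2} embedded such limits in $\R^{2n+1}$.

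For $\RCD$ spaces the known results are of a different kind. Ambrosio-Honda-Portegies-Tewodrose \cite{AHPT} obtained embeddings into $L^2$ which are asymptotically isometric in an integral sense. Honda \cite{HondaImm} and Huang \cite{Huang} showed that isometric immersions with additional regularity are very restrictive. For instance, a compact non-collapsed space with an isometrically immersing eigenmap is a smooth manifold \cite{Huang}. Bi-Lipschitz embeddings are known for balls in Alexandrov spaces \cite{Zolotov} and for Reifenberg subsets of non-collapsed limits \cite{CN}; see also \cite{OpenAI} for charts at regular points. These control lengths only up to a factor. A necessary condition for a positive answer, universal infinitesimal Hilbertianity, was established in \cite{NPS}.

We answer Question \ref{q} affirmatively, in the approximation form of the theorems of Nash and Gromov.

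\begin{theorem}[Nash's theorem for $\RCD$ spaces]\label{thm:main}
Let $(X,\dist,\meas)$ be an $\RCD(K,N)$ space with $K\in\R$ and $N\in[1,\infty)$, and put $n:=\lfloor N\rfloor$. Let $f:X\to\R^q$ satisfy $\Lip(f)<1$ and let $\varepsilon:X\to(0,\infty)$ be continuous.
\begin{enumerate}
\item If $q\ge n$, there is an intrinsic isometry $F:X\to\R^q$ with $|F-f|\le\varepsilon$.
\item If $q\ge 2n+1$, then $F$ can also be chosen injective.
\end{enumerate}
In particular $X$ has an isometric embedding into $\R^{2n+1}$.
\end{theorem}

The bounds on $q$ in (1) and (2) are sharp for $X=\R^n$. For (2) this is because a transverse double point of a map $\R^n\to\R^{2n}$ survives small continuous perturbations.

The theorem gives a purely metric meaning to the letter R in $\RCD$.

\begin{corollary}[Characterization of $\RCD$ spaces]\label{cor:char}
Let $(X,\dist,\meas)$ be a $\CD(K,N)$ space with $N<\infty$ and $\supp\meas=X$. The following are equivalent.
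\begin{enumerate}
\item $(X,\dist,\meas)$ is an $\RCD(K,N)$ space.
\item $(X,\dist)$ has an isometric embedding into some Euclidean space.
\end{enumerate}
In this case every length preserving map $F:X\to\R^q$ satisfies $\sum_i\di F_i\otimes\di F_i=g$ $\meas$-a.e.
\end{corollary}

Together with Petrunin's theorem quoted above, Theorem \ref{thm:main}(1) also gives the following.

\begin{corollary}
Every compact $\RCD(K,N)$ space is an inverse limit of Euclidean polyhedra of dimension at most $N$, with $1$-Lipschitz bonding maps.
\end{corollary}

\subsection{Key idea; pull-back by the square root of the heat kernel}

The starting point is the method of Honda \cite{Honda}. To study a rough metric $g$, he works with the pull-back metric $g_t$ under the heat kernel map $x\mapsto p(x,\cdot,t)\in L^2(X,\meas)$ of \cite{BBG,AHPT}, proves an exact formula for $t>0$, and lets $t\to0^+$. The normalized metrics $g_t$ converge in $L^p$ for finite $p$, but in general not in $L^\infty$ \cite{AHPT}. Since we must control every curve, we use instead
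\begin{equation}\label{eq:sqrt}
\Phi_t(x):=\sqrt{8I(t)\,p(x,\cdot,t)}\in L^2(X,\meas),\qquad I(t):=\int_0^te^{2Ks}\di s.
\end{equation}
Its pull-back metric is the normalized Fisher metric of the heat kernel. This metric was studied in \cite{ISS}, and recently by Ge \cite{Ge} and Chow-Koirala \cite{CK}, who use the fact that it is bounded above by $g$. The proof then has three steps.

First, the two local Poincar\'e inequalities for the heat flow have constants which match as $t\to0^+$. One of them says that $\Phi_t$ is $1$-Lipschitz. The other says that for every $1$-Lipschitz function $f$ on $X$, the function $y\mapsto\int fy^2\di\meas/\int y^2\di\meas$ has gradient at most $e^{-Kt}$ along $\Phi_t(X)$, in all ambient directions. Its composition with $\Phi_t$ is the heat flow of $f$. After discretization, every $1$-Lipschitz map on a ball of $X$ almost factors through an open subset of some $\R^k$, with almost no loss in the Lipschitz constants. This is close in spirit to the construction of Gigli-Mantegazza \cite{GM}.

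Second, we remove the dependence on $k$, which blows up as $t\to0^+$. The Bakry-\'Emery estimate shows that on every small ball our map takes values in an $n$-plane, up to an error with small Lipschitz constant. The planes of neighbouring balls need not be close to each other. Nevertheless, a quantitative general position argument deforms the map into an $n$-dimensional polyhedron by a perturbation with small Lipschitz constant.

Third, we fold the polyhedron isometrically and conclude by Baire's theorem. This step follows known lines: the semicontinuity of \eqref{eq:intr} comes from \cite{Pet}, and category arguments for isometric maps appear in \cite{KSS}.

Section \ref{sec2} collects the facts we need. Sections \ref{sec3} and \ref{sec4} carry out the first two steps. Section \ref{sec5} contains the third step and the proofs of the results of subsection \ref{sub:main}.

\section{$\RCD(K,N)$ spaces}\label{sec2}
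\subsection{Definition and basic properties}

An $\RCD(K,N)$ space is a $\CD(K,N)$ space with full support whose Cheeger energy is a quadratic form. Except in subsection \ref{sub:char}, $(X,\dist,\meas)$ is such a space, $N\in[1,\infty)$ and $n=\lfloor N\rfloor$. Thus $n\ge1$ and $N<n+1$.

We write $\Lip(f)$ for the Lipschitz constant of a map and
\[
\lip f(x):=\limsup_{y\to x}\frac{|f(y)-f(x)|}{\dist(x,y)}.
\]
The space $X$ is proper and geodesic, so $\lip f\le L$ everywhere implies $\Lip(f)\le L$. We use four further standard facts.

\begin{enumerate}
\item[(F1)] By the Bishop-Gromov inequality \cite{Sturm}, for $0<\rho\le R\le20$ every ball of radius $R$ is covered by at most $C(K,N)(R/\rho)^N$ balls of radius $\rho$. Hence, by greedy colouring, there is $M=M(K,N)$ such that for $\rho\le1$ every $\rho$-separated set is a union of $M$ sets which are $10\rho$-separated.
\item[(F2)] A locally Lipschitz function with $|\nabla f|\le L$ a.e. on $B_{2r}(x)$ is $L$-Lipschitz on $B_r(x)$. This is the local form of the Sobolev-to-Lipschitz property \cite{AGS14}.
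\item[(F3)] For all $x\in X$ and $r>0$ there is a Lipschitz function $\chi\in D(\Delta)$ with $0\le\chi\le1$, $\chi=1$ on $B_r(x)$, $\chi=0$ outside $B_{2r}(x)$ and $\Delta\chi\in L^\infty$ \cite[Lem.3.1]{MN}.
\item[(F4)] The tangent module has dimension at most $N$ \cite{Han}. Thus for Lipschitz functions $f_1,\dots,f_k$ the matrix $(\langle\nabla f_i,\nabla f_j\rangle)_{ij}$ has rank at most $n$ a.e.
\end{enumerate}

\subsection{Heat kernel}

The heat flow is given by $h_tf(x)=\int f\di\nu_{x,t}$, where $\nu_{x,t}:=p(x,\cdot,t)\meas$ is a probability measure. The Gaussian estimates \cite{JLZ} and the Bishop-Gromov inequality give $p>0$ and
\begin{equation}\label{eq:moment}
\int_X\dist(x,y)\di\nu_{x,t}(y)\le C_0\sqrt t\qquad\forall x\in X,\ \forall t\in(0,1],
\end{equation}
with $C_0=C_0(K,N)$. With $I(t)$ as in \eqref{eq:sqrt}, we have \cite{AGS14,AGS15}
\begin{align}
|\nabla h_tf|^2&\le e^{-2Kt}h_t|\nabla f|^2&&\text{a.e., for }f\in H^{1,2},\label{eq:BE}\\
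2I(t)|\nabla h_tf|^2&\le h_t(f^2)-(h_tf)^2&&\text{a.e., for }f\in L^2\cap L^\infty,\label{eq:rev}\\
h_t(f^2)-(h_tf)^2&\le 2e^{-2Kt}I(t)\Lip(f)^2&&\text{everywhere, for Lipschitz }f.\label{eq:poinc}
\end{align}
In particular, for $f\in L^2\cap L^\infty$,
\begin{equation}\label{eq:reg}
\Lip(h_tf)\le(2I(t))^{-1/2}\|f\|_{L^\infty}.
\end{equation}

\subsection{Intrinsic isometries}

Let $(A,\dist)$ be a compact metric space and let $F:A\to\R^q$ be continuous. Define the \textit{defect} of $F$ by
\[
\Def_A(F):=\inf_{\eta>0}\ \sup\Big\{\dist(x_0,x_l)-\sum_{i=1}^l|F(x_i)-F(x_{i-1})| : (x_i)_{i=0}^l\text{ is an $\eta$-chain in }A\Big\}\ge0.
\]
We call the sum the \textit{image length} of the chain. The defect does not increase when $F$ is restricted to a smaller set. If $A$ is a length space, then $F$ is an intrinsic isometry exactly when it is $1$-Lipschitz and $\Def_A(F)=0$. Recall that a map is \textit{light} if its fibres are totally disconnected. The next two lemmas are elementary; compare \cite{Pet}.

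\begin{lemma}\label{lem:usc}
The defect $\Def_A$ is upper semicontinuous for uniform convergence.
\end{lemma}
\begin{proof}
Fix $\eta$ and cover $A$ by $m$ sets of diameter at most $\eta$. Given an $\eta$-chain, take a shortest subsequence which is an $\eta$-chain with the same endpoints. Its image length is no larger. Its nonconsecutive points are more than $\eta$ apart, so it has at most $2m$ points. Therefore the supremum in the definition is a $4m$-Lipschitz function of $F$. An infimum of continuous functions is upper semicontinuous.
\end{proof}

\begin{lemma}\label{lem:light}
We have $\Def_A(F)=0$ if and only if $F$ is light and $\ell(F\circ\gamma)\ge\ell(\gamma)$ for every continuous curve $\gamma$ in $A$.
\end{lemma}
\begin{proof}
Let $\Def_A(F)=0$. Two points of a connected subset of a fibre are joined by arbitrarily fine chains of image length zero, so they coincide. Fine chains along a curve show that $\ell(F\circ\gamma)$ is at least the distance between the endpoints of $\gamma$. Applying this to subarcs gives $\ell(F\circ\gamma)\ge\ell(\gamma)$.

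For the converse, note first that lightness has the following consequence.
\begin{itemize}
\item[$(*)$] For each $\alpha>0$ there is $\beta>0$ such that every $\beta$-chain of image length at most $\beta$ has diameter at most $\alpha$.
\end{itemize}
Otherwise a Hausdorff limit of chains would be a nontrivial continuum inside a fibre.

Suppose $\Def_A(F)>0$. By compactness there are $x,y\in A$, a number $0<L<\dist(x,y)$, and $\eta_j$-chains of image length at most $L$, with $\eta_j\to0$, whose endpoints converge to $x$ and $y$. For $s\in[0,L]$ let $\gamma_j(s)$ be the last point of the $j$-th chain up to which the image length is at most $s$. The subchain between $\gamma_j(s)$ and $\gamma_j(s')$ has image length at most $|s-s'|+o(1)$. By $(*)$ the maps $\gamma_j$ are asymptotically equicontinuous and $\gamma_j(0)\to x$. So a subsequence converges uniformly to a continuous curve $\gamma:[0,L]\to A$ from $x$ to $y$, and $F\circ\gamma$ is $1$-Lipschitz. Then $\dist(x,y)\le\ell(\gamma)\le L$, a contradiction.
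\end{proof}

\section{The square root of the heat kernel}\label{sec3}

Throughout this section we fix a compact set $A\subset X$ and $\epsilon\in(0,1)$.

\subsection{Factorization of Lipschitz functions}

We construct a finite dimensional version of \eqref{eq:sqrt}. Choose $t\in(0,1]$ with $e^{-Kt}<1+\epsilon$ and $C_0\sqrt t<\epsilon$. Then choose $\lambda\in(0,1)$ so small that
\begin{equation}\label{eq:lambda}
\frac1{1-\lambda}\Big(e^{-Kt}+\frac{\lambda}{\sqrt{2I(t)}}\Big)<1+\epsilon,\qquad \lambda+\frac{C_0\sqrt t}{1-\lambda}\le\epsilon.
\end{equation}
By \eqref{eq:moment} there is a closed ball $B$ with $\nu_{x,t}(B)\ge1-\lambda$ for all $x\in A$. Cover $B$ by finitely many balls $B_{\lambda/2}(x_i)$, take the corresponding cut-off functions $\chi_i$ from (F3), and put $\psi_i:=\chi_i\prod_{j<i}(1-\chi_j)$. Discard those $\psi_i$ which vanish identically.

We obtain nonnegative Lipschitz functions $\psi_1,\dots,\psi_k\in D(\Delta)$ with bounded Laplacians. Each $\psi_i$ vanishes outside $B_\lambda(x_i)$, and $\sum_i\psi_i\le1$ with equality on $B$. Define
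\begin{equation}\label{eq:Phi}
w_i:=h_t\psi_i>0,\qquad \Phi:=\sqrt{8I(t)}\,(\sqrt{w_1},\dots,\sqrt{w_k}):X\to\R^k.
\end{equation}
For a function $f$ on $X$ define
\[
\hat f(y):=\frac1{|y|^2}\sum_{i=1}^ky_i^2f(x_i),\qquad y\in\R^k\setminus\{0\}.
\]

\begin{proposition}\label{prop:factor}
The map $\Phi$ is $1$-Lipschitz. There is an open set $U\subset\R^k\setminus\{0\}$ containing $\Phi(A)$ such that every Lipschitz map $f:X\to\R^q$ satisfies
\begin{equation}\label{eq:factor}
\|D\hat f\|\le(1+\epsilon)\Lip(f)\quad\text{on }U,\qquad |\hat f\circ\Phi-f|\le\epsilon\Lip(f)\quad\text{on }A,
\end{equation}
where $\|\cdot\|$ is the operator norm.
\end{proposition}
\begin{proof}
For $c\in\R^k$ the Cauchy-Schwarz inequality gives $(\sum_ic_i\psi_i)^2\le\sum_ic_i^2\psi_i$. So \eqref{eq:rev} yields
\[
2I(t)\Big|\sum_ic_i\nabla w_i\Big|^2\le\sum_ic_i^2w_i\qquad\text{a.e.}
\]
Both sides are quadratic forms in $c$, so at almost every $x$ this holds for all $c$. Given a unit vector $e\in\R^k$, take $c_i=e_i/\sqrt{w_i(x)}$. We get $|\nabla\langle e,\Phi\rangle|\le1$ a.e. By (F2), $\Phi$ is $1$-Lipschitz.

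Since $f\mapsto\hat f$ is linear, it suffices to prove \eqref{eq:factor} for real valued $1$-Lipschitz $f$. We have $\partial_i\hat f(y)=2|y|^{-2}y_i(f(x_i)-\hat f(y))$. A weighted mean minimizes the weighted quadratic deviation, so for every $c\in\R$
\[
|\nabla\hat f(y)|^2\le\frac4{|y|^4}\sum_iy_i^2(f(x_i)-c)^2.
\]
Let $x\in A$, $y=\Phi(x)$, $c=h_tf(x)$ and $W:=\sum_iw_i(x)\ge1-\lambda$. The right hand side is then
\[
\frac{1}{2I(t)W^2}\sum_i\int_X(f(x_i)-c)^2\psi_i\di\nu_{x,t}.
\]
We have $|f(x_i)-f|\le\lambda$ where $\psi_i\ne0$. So Minkowski's inequality and \eqref{eq:poinc} give
\[
\Big(\sum_i\int_X(f(x_i)-c)^2\psi_i\di\nu_{x,t}\Big)^{1/2}\le\lambda+e^{-Kt}\sqrt{2I(t)}.
\]
By \eqref{eq:lambda}, $|\nabla\hat f|$ is bounded on $\Phi(A)$ by a constant smaller than $1+\epsilon$, independent of $f$. Now $\nabla\hat f(y)$ is a continuous function of $y$ and of the vector $(f(x_i)-f(x_1))_i$, which ranges in a bounded set. Hence the first estimate in \eqref{eq:factor} holds on a neighbourhood $U$ of $\Phi(A)$ independent of $f$.

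Finally, \eqref{eq:moment} and \eqref{eq:lambda} give
\[
|\hat f(\Phi(x))-f(x)|\le\frac1W\sum_i\int_X\big(\lambda+\dist(x,\cdot)\big)\psi_i\di\nu_{x,t}\le\lambda+\frac{C_0\sqrt t}{1-\lambda}\le\epsilon.\qedhere
\]
\end{proof}

\subsection{Flatness at small scales}

For a linear subspace $V\subset\R^k$ let $\pi_V$ and $\pi_V^\perp$ be the orthogonal projections onto $V$ and $V^\perp$.

\begin{definition}
A map $u:X\to\R^k$ is \textit{$\theta$-flat} on a set $S\subset X$ if there is a linear subspace $V$ with $\dim V\le n$ such that $\pi_V^\perp u$ is $\theta$-Lipschitz on $S$.
\end{definition}

The next result holds uniformly, at singular points too. Its proof uses the monotonicity of heat averages of a Gram matrix. This device is familiar from the study of harmonic functions of linear growth and of splitting maps; compare \cite{CCM,CJN}.

\begin{proposition}\label{prop:flat}
For every $\theta>0$ there is $r>0$ such that $\Phi$ is $\theta$-flat on $B_r(x)$ for all $x\in A$.
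\end{proposition}
\begin{proof}
We first treat $w=(w_1,\dots,w_k)$. In this proof constants may depend on $K,N,A,t$ and the $\psi_i$. Let $G:=(\langle\nabla w_i,\nabla w_j\rangle)_{ij}$. Its entries lie in $L^1\cap L^\infty$.

Let $e\in\R^k$ be a unit vector, $\psi:=\sum_ie_i\psi_i$ and $f:=h_t\psi$. Since $h_sf-f=\int_0^sh_{t+\tau}\Delta\psi\di\tau$, estimate \eqref{eq:reg} gives $\Lip(h_sf-f)\le Cs$. Together with \eqref{eq:BE} this gives $|\nabla f|^2\le h_s|\nabla f|^2+C_1s$ a.e., for $s\in(0,1]$. Put $G_s:=h_sG+C_1s\,\mathrm{Id}$. In the order of symmetric matrices,
\begin{equation}\label{eq:gram}
G\le G_s\ \text{ a.e.},\qquad G_{s}\le G_{s'}\ \text{ for }0<s\le s'\le1,\qquad \Lip(G_s)\le \frac{C}{\sqrt s}.
\end{equation}
Here the second inequality follows by applying $h_s$ to $G\le G_{s'-s}$, and the third follows from \eqref{eq:reg}.

Let $\mu\in(0,1/2)$, $J:=\lceil1/\mu\rceil$ and $s_j:=\mu^{2j}$. Fix $x\in X$. The function $s\mapsto\tr G_s(x)$ is monotone and bounded, so for some $j\in\{1,\dots,J\}$
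\[
\tr\big(G_{s_{j-1}}(x)-G_{s_{j+1}}(x)\big)\le C\mu.
\]
Write $s:=s_j$ and $\tau:=s_{j+1}=\mu^2s$. Then $s+\tau\le s_{j-1}$, and so
\[
\int_X\tr(G_s-G)\di\nu_{x,\tau}=\tr\big(G_{s+\tau}(x)-G_\tau(x)\big)\le C\mu.
\]
The matrix $G_s-G$ is nonnegative, so its trace bounds its norm. By \eqref{eq:moment} and \eqref{eq:gram} we also have $\int\|G_s-G_s(x)\|\di\nu_{x,\tau}\le C\mu$. Therefore
\[
\int_X\|G-G_s(x)\|\di\nu_{x,\tau}\le C\mu.
\]
By (F4), $G_s(x)$ is within $C\mu$ of a symmetric matrix of rank at most $n$. Let $V$ be the range of that matrix. For a unit vector $e\perp V$ and a.e. $z\in B_{2\sqrt\tau}(x)$, \eqref{eq:gram} gives
\[
|\nabla\langle e,w\rangle|^2(z)\le\langle G_s(z)e,e\rangle\le\langle G_s(x)e,e\rangle+C\mu\le C\mu.
\]
By (F2), $\pi_V^\perp w$ is $C\sqrt\mu$-Lipschitz on $B_r(x)$ whenever $r\le\mu^{J+1}$.

Now $\Phi=S\circ w$ with $S$ smooth on $(0,\infty)^k$, and $w$ maps the closed $1$-neighbourhood of $A$ into a compact convex subset of $(0,\infty)^k$. For $x\in A$ let $L:=DS(w(x))$. Then $\|L\|\le C$, and $\Phi-Lw$ is $Cr$-Lipschitz on $B_r(x)$. Using the subspace $L(V)$, we see that $\Phi$ is $C(\sqrt\mu+r)$-flat on $B_r(x)$. It remains to take $\mu$ small.
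\end{proof}

\section{Approximation by $n$-dimensional polyhedra}\label{sec4}

The deformation constructed in this section uses only (F1) and the fact that $X$ is proper and geodesic.

\subsection{General position and interpolation}

\begin{definition}
A map $u:X\to\R^n$ is \textit{$(\kappa,\rho)$-light} if $\diam u(S)\ge\kappa\rho$ for every connected set $S\subset X$ with $\diam S>4\rho$.
\end{definition}

This is a one-scale relative of the Lipschitz light maps of \cite{ChK}. The next lemma is a quantitative form of the classical fact that a generic map from an $n$-dimensional compactum to $\R^n$ is light. It is essential that $\kappa$ does not depend on $\rho$.

\begin{lemma}\label{lem:generic}
For every $\delta\in(0,1]$ there is $\kappa=\kappa(\delta,K,N)\in(0,1)$ with the following property. If $u:X\to\R^n$ is $1$-Lipschitz and $\rho\in(0,1]$, then there is $\xi:X\to\R^n$ with $\Lip(\xi)\le\delta$ and $|\xi|\le\delta\rho$ such that $u+\xi$ is $(\kappa,\rho)$-light.
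\end{lemma}
\begin{proof}
Rescaling the source and the target, we may assume $\rho=1$; this preserves (F1). Say that a set \textit{crosses} $b\in X$ if it meets the sphere $\{\dist(b,\cdot)=s\}$ for every $s\in(1,2)$.

\smallskip
\textit{Claim.} For each $\delta'\in(0,1]$ there is $\kappa'=\kappa'(\delta',K,N)>0$ as follows. Given a $2$-Lipschitz map $v:X\to\R^n$ and $b\in X$, there is $\xi_b:X\to\R^n$ vanishing outside $B_2(b)$, with $\Lip(\xi_b)\le\delta'$ and $|\xi_b|\le\delta'$, such that $\diam(v+\xi_b)(S)\ge\kappa'$ for every set $S$ crossing $b$.

\smallskip
Since $N<n+1$, we can fix an integer $m\ge2$ with $m(n+1-N)>n$. Put
\[
J_i:=\Big[1+\frac{2i-1}{2m+1},\,1+\frac{2i}{2m+1}\Big]\quad(1\le i\le m),\qquad \beta:=\frac{\delta'}{4m+2}.
\]
For $z=(z_1,\dots,z_m)\in(\R^n)^m$ with all $|z_i|\le\beta$, let $\gamma_z:\R\to\R^n$ be the continuous map which equals $z_i$ on $J_i$, vanishes outside $(1,2)$, and is affine on the remaining intervals. Then $\xi_b:=\gamma_z(\dist(b,\cdot))$ has the required support and bounds. We have to choose $z$.

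Let $\kappa'\in(0,1)$ and cover $B_2(b)$ by at most $C(\kappa')^{-N}$ balls of radius $\kappa'$. On each of them $\dist(b,\cdot)$ varies by at most $2\kappa'$. By averaging, there is $s_i\in J_i$ such that the sphere of radius $s_i$ meets at most $C(\kappa')^{1-N}$ of these balls. Let $Y_i$ be the set of their centres.

If some $S$ crossing $b$ has $\diam(v+\xi_b)(S)<\kappa'$, then there are $y_i\in Y_i$ with
\[
|v(y_i)+z_i-v(y_1)-z_1|\le5\kappa'\qquad(2\le i\le m).
\]
The set of $z$ for which such $y_i$ exist has Lebesgue measure at most
\[
C\beta^n(\kappa')^{m(1-N)+n(m-1)}=C\beta^n(\kappa')^{m(n+1-N)-n},
\]
where $C=C(K,N)$. The exponent is positive. So for small $\kappa'$ this is less than the measure of all admissible $z$. The claim follows.

\smallskip
Let $Z=Z_1\cup\dots\cup Z_M$ be a maximal $1$-separated set, with each $Z_c$ being $10$-separated. Put
\[
\delta_1:=\delta/2,\qquad \delta_{c+1}:=\min\{\delta_c/2,\ \kappa'(\delta_c)/8\}.
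\]
Starting from $u_0:=u$, apply the claim to $v=u_{c-1}$, $\delta'=\delta_c$ and each $b\in Z_c$, and set $u_c:=u_{c-1}+\sum_{b\in Z_c}\xi_b$. The supports in this sum are well separated, so $u_c-u_{c-1}$ is $\delta_c$-Lipschitz and bounded by $\delta_c$. As $\sum_c\delta_c\le\delta$, each $u_c$ is $2$-Lipschitz, and $\xi:=u_M-u$ satisfies the required bounds.

A connected set $S$ with $\diam S>4$ meets $B_1(b)$ for some $c$ and some $b\in Z_c$. It is not contained in $B_2(b)$, so it crosses $b$. Since $|u_M-u_c|\le2\delta_{c+1}\le\kappa'(\delta_c)/4$, we get $\diam u_M(S)\ge\kappa'(\delta_c)/2$. Take $\kappa:=\min_{c\le M}\kappa'(\delta_c)/2$.
\end{proof}

\begin{definition}
Let $u,v$ be maps from a set $S$ to Euclidean spaces. We say that $v$ is \textit{piecewise affine in $u$} on $S$ if there are finitely many affine maps $L_i$ such that for each $x\in S$ we have $v(x)=L_i(u(x))$ for some $i$. We say that $u$ is \textit{thin} on $S$ if $u(S)$ lies in a finite union of affine subspaces of dimension at most $n$.
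\end{definition}

If $u$ is thin on $S$ and $v$ is piecewise affine in $u$ on $S$, then $v$ is thin on $S$.

\begin{lemma}\label{lem:interp}
Let $u:X\to\R^n$ be $2$-Lipschitz and $(\kappa/2,\rho)$-light. To every map $\zeta$ from $X$ to a Euclidean space one can assign a map $T\zeta$ with the same target such that the following hold.
\begin{enumerate}
\item $T\zeta$ is piecewise affine in $u$ on every bounded set.
\item If $\zeta$ is $\theta$-Lipschitz on $B_{6\rho}(x)$, then $|T\zeta(x)-\zeta(x)|\le5\rho\theta$ and $\lip(T\zeta)(x)\le C_2\theta/\kappa$, where $C_2=C_2(n)$.
\end{enumerate}
The operator $T$ is linear and acts componentwise.
\end{lemma}
\begin{proof}
Scale a standard periodic triangulation of $\R^n$ so that the stars of its vertices have diameter less than $\kappa\rho/2$ and its barycentric coordinate functions $\lambda_v$ are $C(n)/(\kappa\rho)$-Lipschitz. Let $Z\subset X$ be a maximal $\rho$-separated set.

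Consider all pairs $\alpha=(v,W)$, where $v$ is a vertex and $W$ is a connected component of the open set $\{\lambda_v\circ u>0\}$. The set $W$ is open, and $\diam W\le4\rho$ by lightness. Choose $b_\alpha\in Z$ with $\dist(b_\alpha,W)<\rho$, and put $\phi_\alpha:=1_W\cdot(\lambda_v\circ u)$.

Since $\lambda_v\circ u$ vanishes on $\partial W$ and $X$ is geodesic, $\phi_\alpha$ is $2C(n)/(\kappa\rho)$-Lipschitz. Moreover $\sum_\alpha\phi_\alpha=1$, with at most $n+1$ nonzero terms at each point. Define
\[
T\zeta:=\sum_\alpha\phi_\alpha\,\zeta(b_\alpha).
\]
Over a bounded set only finitely many simplices and finitely many points of $Z$ occur. This gives (1).

If $\phi_\alpha(x)\ne0$ then $\dist(x,b_\alpha)<5\rho$, which gives the first estimate in (2). For $\dist(x,y)\le\rho$ write
\[
T\zeta(y)-T\zeta(x)=\sum_\alpha(\phi_\alpha(y)-\phi_\alpha(x))(\zeta(b_\alpha)-\zeta(x)).
\]
At most $2n+2$ terms are nonzero, and each of them has $b_\alpha\in B_{6\rho}(x)$. This gives the second estimate.
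\end{proof}

\subsection{Deformation into a polyhedron}

The two lemmas allow us to make a flat map thin on one ball. The difficulty is to do so without spoiling the balls already treated. For this reason the induction below carries an arbitrary list $\zeta$ of auxiliary functions. Their Lipschitz constants may grow by a large factor, but that factor does not depend on the accuracy $\omega$.

\begin{proposition}\label{prop:thin}
For every integer $c\ge0$ and every $\epsilon\in(0,1)$ there are $\theta_c(\epsilon)\in(0,1]$ and $\Lambda_c(\epsilon)\ge1$, depending only on $c,\epsilon,K,N$, with the following property.

Let $r\in(0,1]$ and let $Z_1,\dots,Z_c\subset X$ be finite $10r$-separated sets with union $Z$. Let $k\ge n$, and let $\Phi:X\to\R^k$ be a $1$-Lipschitz map which is $\theta_c(\epsilon)$-flat on $B_{4r}(a)$ for every $a\in Z$. Let $\zeta:X\to\R^l$ have $1$-Lipschitz components, and let $\omega>0$. Then there are $\Phi^*:X\to\R^k$ and $\zeta^*:X\to\R^l$ such that
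\begin{enumerate}
\item $|\Phi^*-\Phi|\le\omega$ and $|\zeta^*-\zeta|\le\omega$;
\item $\Lip(\Phi^*-\Phi)\le\epsilon$, and the components of $\zeta^*$ are $\Lambda_c(\epsilon)$-Lipschitz;
\item the pair $(\Phi^*,\zeta^*)$ is thin on $\bigcup_{a\in Z}B_r(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on $c$. For $c=0$ take $\theta_0=\Lambda_0=1$ and change nothing. Let $c\ge1$.

\smallskip
\textit{Step 1: constants.} Put
\[
\epsilon':=\epsilon/8,\qquad\Lambda':=\Lambda_{c-1}(\epsilon'),\qquad\delta:=\frac{\epsilon'}{\sqrt n\,\Lambda'},
\]
and let $\kappa=\kappa(\delta,K,N)$ be given by Lemma \ref{lem:generic}. Define
\[
\theta_c(\epsilon):=\min\Big\{\theta_{c-1}(\epsilon'),\ \frac{\epsilon'}{1+C_2/\kappa}\Big\},\qquad\Lambda_c(\epsilon):=2\Lambda'+\frac{C_2}\kappa+1.
\]
Given the data of the proposition, choose $\rho>0$ so small that
\begin{equation}\label{eq:rho}
6\rho\le r,\qquad 16\sqrt k\,\Lambda'\rho/r\le\epsilon',\qquad 9\sqrt{k+l}\,\rho\le\omega,
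\end{equation}
and put $\omega':=\kappa\rho/8$.

\smallskip
\textit{Step 2: the induction hypothesis.} For $a\in Z_c$ choose a subspace $V_a$ such that $\pi_a^\perp\Phi$ is $\theta_c(\epsilon)$-Lipschitz on $B_{4r}(a)$, where $\pi_a:=\pi_{V_a}$. Enlarging $V_a$, we may assume $\dim V_a=n$. Lemma \ref{lem:generic} gives $\xi_a:X\to V_a$ with $\Lip(\xi_a)\le\delta$ and $|\xi_a|\le\delta\rho$ such that $\pi_a\Phi+\xi_a$ is $(\kappa,\rho)$-light.

Apply the case $c-1$, with parameters $\epsilon'$ and $\omega'$, to $Z_1,\dots,Z_{c-1}$, to $\Phi$, and to the enlarged list consisting of
\begin{itemize}
\item the components of $\zeta$;
\item the coordinates of $\delta^{-1}\xi_a$ in an orthonormal basis of $V_a$, for $a\in Z_c$;
\item the functions $d_a:=\dist(a,\cdot)$, for $a\in Z_c$.
\end{itemize}
Denote the resulting maps by $\Phi'$, $\zeta'$, $\delta^{-1}\xi_a'$ and $d_a'$. Then $\Lip(\xi_a')\le\delta\sqrt n\Lambda'=\epsilon'$, and
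\begin{equation}\label{eq:old}
\Xi:=\big(\Phi',\zeta',(\xi_a',d_a')_{a\in Z_c}\big)\quad\text{is thin on}\quad S:=\bigcup_{b\in Z_1\cup\dots\cup Z_{c-1}}B_r(b).
\end{equation}

\smallskip
\textit{Step 3: local corrections.} The map $u_a:=\pi_a\Phi'+\xi_a':X\to V_a$ is $2$-Lipschitz. It differs from $\pi_a\Phi+\xi_a$ by at most $2\omega'=\kappa\rho/4$, so it is $(\kappa/2,\rho)$-light. Let $T_a$ be the operator of Lemma \ref{lem:interp} for $u_a$. We apply it to the \textit{original} maps $\pi_a^\perp\Phi$ and $\zeta$, and define on $B_{3r}(a)$
\[
D_a:=u_a+T_a(\pi_a^\perp\Phi)-\Phi',\qquad E_a:=T_a\zeta-\zeta'.
\]
Note that
\[
D_a=\xi_a'+\big(T_a(\pi_a^\perp\Phi)-\pi_a^\perp\Phi\big)+\pi_a^\perp(\Phi-\Phi').
\]
Since $B_{6\rho}(x)\subset B_{4r}(a)$ for $x\in B_{3r}(a)$, Lemma \ref{lem:interp} gives
\begin{equation}\label{eq:D}
\lip D_a\le\epsilon'+(1+C_2/\kappa)\theta_c(\epsilon)+\epsilon'\le3\epsilon'.
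\end{equation}
Each component of $E_a$ has pointwise Lipschitz constant at most $C_2/\kappa+\Lambda'$. All components of $D_a$ and $E_a$ are bounded in absolute value by $\rho+5\rho+2\omega'\le8\rho$.

\smallskip
\textit{Step 4: gluing.} Multiplication by a cut-off function would destroy thinness, so we truncate instead. For a vector $y\in\R^j$ and $s\ge0$ let $[y]_s$ be the nearest point to $y$ in the cube $[-s,s]^j$. It is piecewise affine in $(y,s)$, and
\[
|[y]_s-[y']_{s'}|\le|y-y'|+\sqrt j\,|s-s'|.
\]
Put
\[
\chi_a:=\frac{16\rho}{r}\max\{2r-d_a',0\}.
\]
Since $|d_a'-d_a|\le\omega'\le r/2$, we have $\chi_a\ge8\rho$ on $B_r(a)$ and $\chi_a=0$ outside $B_{5r/2}(a)$. By \eqref{eq:rho}, $\sqrt k\Lip(\chi_a)\le\epsilon'$. Define
\[
\Phi^*:=\Phi'+\sum_{a\in Z_c}[D_a]_{\chi_a},\qquad\zeta^*:=\zeta'+\sum_{a\in Z_c}[E_a]_{\chi_a},
\]
where each summand is extended by zero outside $B_{3r}(a)$. These balls are disjoint.

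Property (1) follows from the bound $8\rho$ on the components and from \eqref{eq:rho}. By \eqref{eq:D} we have $\lip(\Phi^*-\Phi)\le\epsilon'+3\epsilon'+\epsilon'\le\epsilon$ everywhere. Likewise each component of $\zeta^*$ has pointwise Lipschitz constant at most $\Lambda_c(\epsilon)$. This proves (2).

On $B_r(a)$ with $a\in Z_c$ no truncation occurs, so
\[
(\Phi^*,\zeta^*)=\big(u_a+T_a(\pi_a^\perp\Phi),\ T_a\zeta\big).
\]
This map is piecewise affine in $u_a$, which takes values in the $n$-dimensional space $V_a$. Hence it is thin on $B_r(a)$.

On the bounded set $S$, each of $u_a$, $T_a(\pi_a^\perp\Phi)$, $T_a\zeta$ and $\chi_a$ is piecewise affine in $\Xi$. So the same is true of $(\Phi^*,\zeta^*)$, which is therefore thin on $S$ by \eqref{eq:old}. This proves (3).
\end{proof}

By a \textit{polyhedron} we mean a connected finite union $P$ of simplices in some $\R^k$. It can be triangulated, and its induced length metric $\dist_P$ is bi-Lipschitz equivalent to the Euclidean distance. We can now summarize Sections \ref{sec3} and \ref{sec4}.

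\begin{theorem}[Polyhedral approximation]\label{thm:poly}
Let $A\subset X$ be a closed ball and let $\epsilon\in(0,1)$. There are a polyhedron $P\subset\R^k$ of dimension at most $n$ and a $(1+\epsilon)$-Lipschitz map $\Psi:X\to\R^k$ with $\Psi(A)\subset P$ such that the following hold.
\begin{enumerate}
\item For every Lipschitz map $f:X\to\R^q$ there is a smooth map $\hat f$ from a neighbourhood of $P$ to $\R^q$ with $\|D\hat f\|\le(1+\epsilon)\Lip(f)$, and with $|\hat f\circ\Psi-f|\le3\epsilon\Lip(f)$ on $A$.
\item For all $x,y\in A$ we have $\dist(x,y)\le(1+\epsilon)\dist_P(\Psi(x),\Psi(y))+6\epsilon$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\Phi$, $U$ and $\hat f$ from Proposition \ref{prop:factor}. Choose $\omega\in(0,\epsilon]$ such that the closed $2\omega$-neighbourhood of $\Phi(A)$ lies in $U$.

If $k\le n$, put $\Psi:=\Phi$. Otherwise use Proposition \ref{prop:flat} to find $r\le1$ such that $\Phi$ is $\theta_M(\epsilon)$-flat on $B_{4r}(a)$ for all $a\in A$. By (F1), a maximal $r$-separated subset of $A$ splits into $M$ sets which are $10r$-separated. Proposition \ref{prop:thin}, with $c=M$ and $\zeta=0$, gives a $(1+\epsilon)$-Lipschitz map $\Psi$ which is thin on $A$ and satisfies $|\Psi-\Phi|\le\omega$.

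In both cases $\Psi(A)$ lies in a finite union of affine subspaces of dimension at most $n$. Intersect this union with the closed cubes of a fine grid which meet $\Psi(A)$, and let $P$ be the component containing the connected set $\Psi(A)$. If the cubes have diameter at most $\omega$, then $P\subset U$.

For $x\in A$ the segment from $\Phi(x)$ to $\Psi(x)$ lies in $U$ and has length at most $\epsilon$. So (1) follows from \eqref{eq:factor}. For (2), apply (1) to $f=\dist(x,\cdot)$ and note that $\hat f$ is $(1+\epsilon)$-Lipschitz on $(P,\dist_P)$.
\end{proof}

\section{Isometric embeddings of $\RCD$ spaces}\label{sec5}
\subsection{Folding polyhedra}

We need the case of polyhedra of Theorem \ref{thm:main}(1). A stronger, piecewise linear, statement is due to Krat and Akopyan \cite{Krat,Akopyan}, following Zalgaller \cite{Zalgaller}. For completeness we derive what we need from the following published result.

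\begin{theorem}[Brehm \cite{Brehm}]\label{thm:brehm}
Let $j\le q$. Every $1$-Lipschitz map from a finite subset of a simplex $\sigma\subset\R^j$ to $\R^q$ extends to a continuous map $\sigma\to\R^q$ which is distance preserving on each simplex of some triangulation of $\sigma$.
\end{theorem}

\begin{lemma}\label{lem:glue}
Let $P$ be a triangulated polyhedron. If $u:P\to\R^q$ is an intrinsic isometry on each closed simplex, then it is an intrinsic isometry on $(P,\dist_P)$.
\end{lemma}
\begin{proof}
The map $u$ is $1$-Lipschitz for $\dist_P$. Each fibre is a finite union of totally disconnected compact sets, hence is totally disconnected. By Lemma \ref{lem:light} it remains to prove $\ell(u\circ\gamma)\ge\ell(\gamma)$ for every curve $\gamma:[0,1]\to P$. We prove this for curves avoiding the $(j-1)$-skeleton, by downward induction on $j$. The case $j>\dim P$ is empty, and $j=0$ is the desired statement.

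Let $\gamma$ avoid the $(j-1)$-skeleton. The preimages of the $j$-simplices under $\gamma$ are disjoint compact sets. So after subdividing we may assume that $\gamma$ meets at most one $j$-simplex $\sigma$. It suffices to show $|\gamma(1)-\gamma(0)|\le\ell(u\circ\gamma)$ for all such curves, since this can then be applied to subarcs. By the induction hypothesis and continuity, this inequality holds for every subarc whose interior avoids $\sigma$. We may therefore assume $\gamma(0),\gamma(1)\in\sigma$.

On each component $(a,b)$ of $[0,1]\setminus\gamma^{-1}(\sigma)$, replace $\gamma$ by the segment from $\gamma(a)$ to $\gamma(b)$. This gives a continuous curve $\gamma'$ in $\sigma$ with
\[
\ell(u\circ\gamma'|_{[a,b]})\le|\gamma(b)-\gamma(a)|\le\ell(u\circ\gamma|_{[a,b]}).
\]
Refining any partition of $[0,1]$ by the endpoints of the components it meets, we deduce $\ell(u\circ\gamma')\le\ell(u\circ\gamma)$. Hence
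\[
|\gamma(1)-\gamma(0)|\le\ell(\gamma')=\ell(u\circ\gamma')\le\ell(u\circ\gamma).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:fold}
Let $P$ be a polyhedron with $\dim P\le q$. Every $1$-Lipschitz map $(P,\dist_P)\to\R^q$ is a uniform limit of intrinsic isometries.
\end{proposition}
\begin{proof}
Triangulate $P$, and let $\mathcal Y$ be the complete metric space of $1$-Lipschitz maps $(P,\dist_P)\to\R^q$ with the uniform distance. By Lemmas \ref{lem:usc} and \ref{lem:glue} and Baire's theorem, it suffices to show that $\{u\in\mathcal Y:\Def_\sigma(u)<\alpha\}$ is dense for each simplex $\sigma$ and each $\alpha>0$.

Let $u\in\mathcal Y$. After a small rescaling, $u$ is $L$-Lipschitz for some $L\in(0,1)$ with $(1-L)\diam\sigma<\alpha$. Let $\pi$ be the nearest point projection of $\R^k$ onto $\sigma$, and put $s(y):=|y-\pi(y)|$. Then $|u-u\circ\pi|\le C_Ps$ on $P$, for a constant $C_P$.

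Given $\beta'>0$, a logarithmic cut-off provides $\beta\in(0,\beta')$ and a Lipschitz function $\chi:[0,\infty)\to[0,1]$ such that
\[
\chi=1\text{ on }[0,\beta],\qquad\chi=0\text{ on }[\beta',\infty),\qquad s|\chi'(s)|\le\frac{1-L}{1+C_P}.
\]
Apply Theorem \ref{thm:brehm} to the restriction of $u/L$ to a fine finite subset of $\sigma$. We get $\iota:\sigma\to\R^q$ with $|L\iota-u|\le\beta$, and $\iota$ is an intrinsic isometry by Lemma \ref{lem:glue}. Put
\[
u':=(1-\chi(s))\,u+\chi(s)\,L\,\iota\circ\pi.
\]
Where $s\ge\beta$ we have $|L\iota\circ\pi-u|\le(1+C_P)s$. So $u'$ is $1$-Lipschitz on each simplex, that is, $u'\in\mathcal Y$. Moreover $|u'-u|\le(1+C_P)\beta'$. Finally $u'=L\iota$ on $\sigma$, so $\Def_\sigma(u')\le(1-L)\diam\sigma<\alpha$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\mathcal X$ be the set of $1$-Lipschitz maps $F:X\to\R^q$ with $|F-f|\le\varepsilon$. It is nonempty, and it is completely metrizable for locally uniform convergence. Fix $o\in X$, and for integers $j\ge1$ put $A_j:=\overline B_j(o)$ and
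\begin{align*}
\mathcal U_j&:=\{F\in\mathcal X:\ \Def_{A_j}(F)<1/j\},\\
\mathcal V_j&:=\{F\in\mathcal X:\ F(x)\ne F(y)\text{ whenever }x,y\in A_j\text{ and }\dist(x,y)\ge1/j\}.
\end{align*}
These sets are open, by Lemma \ref{lem:usc} and by compactness respectively.

\smallskip
\textit{Step 1: $\mathcal U_j$ is dense if $q\ge n$.} Let $F_0\in\mathcal X$. Replacing $F_0$ by $(1-s)F_0+sf$ with small $s>0$, we may assume that $\Lip(F_0)<1$ and that $|F_0-f|<\varepsilon$ everywhere. Choose $L$ with
\[
\Lip(F_0)<L<1,\qquad 2j(1-L)<1/j.
\]
Let $\epsilon>0$ be so small that $|F_0-f|+4\epsilon\le\varepsilon$ on $A_{j+2}$ and
\begin{equation}\label{eq:eps}
(1+\epsilon)\Lip(F_0)<L,\qquad L(1+\epsilon)+4\epsilon\le1,\qquad 2j\Big(1-\frac L{1+\epsilon}\Big)+6\epsilon<\frac1j.
\end{equation}
Apply Theorem \ref{thm:poly} to $A_{j+2}$ and $\epsilon$. We obtain $P$, $\Psi$ and a smooth map $\hat F_0$ with $\|D\hat F_0\|\le(1+\epsilon)\Lip(F_0)<L$.

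Let $\chi:X\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $A_j$ and to $0$ outside $A_{j+1}$. For any $L$-Lipschitz map $v:(P,\dist_P)\to\R^q$ with $|v-\hat F_0|\le\epsilon$, define
\begin{equation}\label{eq:Fv}
F_v:=(1-\chi)F_0+\chi\,v\circ\Psi.
\end{equation}
On $A_{j+2}$ we have $|v\circ\Psi-F_0|\le4\epsilon$. A geodesic of length at most $1$ starting in $A_{j+1}$ stays in $A_{j+2}$, so $\Psi$ maps it to a curve in $P$. Thus
\begin{equation}\label{eq:local}
\dist_P(\Psi(x),\Psi(y))\le(1+\epsilon)\dist(x,y)\qquad\text{if }x\in A_{j+1},\ \dist(x,y)\le1.
\end{equation}
Therefore $\lip F_v\le L(1+\epsilon)+4\epsilon\le1$ everywhere. It follows that $F_v\in\mathcal X$ and $|F_v-F_0|\le4\epsilon$.

By Proposition \ref{prop:fold} applied to $\hat F_0/L$, we can take $v=L\iota$ with $\iota$ an intrinsic isometry of $P$. By \eqref{eq:local}, for $\eta\le1$ the map $\Psi$ sends $\eta$-chains in $A_j$ to $2\eta$-chains in $(P,\dist_P)$. Since $\Def_P(\iota)=0$, Theorem \ref{thm:poly}(2) and \eqref{eq:eps} give
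\[
\Def_{A_j}(F_v)\le\sup_{x,y\in A_j}\big(\dist(x,y)-L\,\dist_P(\Psi(x),\Psi(y))\big)\le2j\Big(1-\frac L{1+\epsilon}\Big)+6\epsilon<\frac1j.
\]
So $F_v\in\mathcal U_j$. Since $\epsilon$ can be arbitrarily small, $\mathcal U_j$ is dense.

\smallskip
\textit{Step 2: $\mathcal V_j$ is dense if $q\ge2n+1$.} We use \eqref{eq:Fv} with $v=\hat F_0+Q$, where $Q:\R^k\to\R^q$ is linear. For small $Q$ this is an admissible choice of $v$. Given two relatively open simplices $\sigma,\sigma'$ of $P$, the triples $(y,y',Q)$ with
\[
y\in\sigma,\qquad y'\in\sigma',\qquad y\ne y',\qquad Q(y-y')=\hat F_0(y')-\hat F_0(y)
\]
form a smooth manifold of dimension at most $2n+kq-q<kq$. Its projection to the space of all $Q$ has measure zero. Hence we can choose $Q$ so that $v$ is injective on $P$.

If now $x,y\in A_j$ and $F_v(x)=F_v(y)$, then $\Psi(x)=\Psi(y)$. Theorem \ref{thm:poly}(2) gives $\dist(x,y)\le6\epsilon<1/j$. So $F_v\in\mathcal V_j$.

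\smallskip
\textit{Step 3: conclusion.} By Baire's theorem there is $F\in\bigcap_j\mathcal U_j$. If $q\ge2n+1$ we can also take $F\in\bigcap_j\mathcal V_j$, and then $F$ is injective. For $j\ge i$ we have $\Def_{A_i}(F)\le\Def_{A_j}(F)<1/j$. Hence $\Def_{A_i}(F)=0$ for all $i$.

Let $x,y\in X$. The right hand side of \eqref{eq:intr} is at most $\dist(x,y)$, because $F$ is $1$-Lipschitz and $X$ is geodesic. For the opposite inequality take $i\ge\dist(o,x)+\dist(x,y)+1$, and consider an $\eta$-chain from $x$ to $y$ with $\eta\le1$. Stop it at its first point whose distance from $x$ is at least $\dist(x,y)$. The stopped chain lies in $A_i$. Since $\Def_{A_i}(F)=0$, its image length is at least $\dist(x,y)-o(1)$ as $\eta\to0^+$, uniformly over all chains. Thus $F$ is an intrinsic isometry, which proves (1) and (2).

For the last assertion take $q=2n+1$, $\varepsilon\equiv1$ and $f=(\dist(o,\cdot)/2,0,\dots,0)$. The resulting map $F$ is injective, length preserving and proper. \hfill$\square$

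\subsection{Proof of Corollary \ref{cor:char}}\label{sub:char}

The implication from (1) to (2) is contained in Theorem \ref{thm:main}.

Assume (2) and let $F:X\to\R^q$ be an isometric embedding. Then $F$ is a homeomorphism onto a closed set, and $\mu:=F_\sharp\meas$ is a Radon measure with support $F(X)$. Composition with $F$ is a bijection between continuous curves in $X$ and continuous curves in $F(X)$. It preserves the lengths of all subarcs, hence also absolute continuity and metric speed.

Every test plan on $(\R^q,|\cdot|,\mu)$ is concentrated on curves in $\supp\mu$. So $F$ identifies the test plans of the two spaces, and therefore their minimal weak upper gradients. By \cite{AGScalc} it identifies their Cheeger energies. The Cheeger energy of a Euclidean space with an arbitrary Radon measure is a quadratic form \cite{GP,DLP}. This proves (1).

Finally, let $X$ be an $\RCD(K,N)$ space and let $F:X\to\R^q$ be length preserving. Since $F$ is $1$-Lipschitz, the tensor $T:=g-\sum_i\di F_i\otimes\di F_i$ is nonnegative. Let $u$ be a test function with bounded Laplacian, and let $\mathbf X_s$ be the regular Lagrangian flow of $\nabla u$ \cite{AT}. The measures $(\mathbf X_s)_\sharp\meas$ are equivalent to $\meas$. For a.e. $x$, the curve $s\mapsto\mathbf X_s(x)$ has speed $|\nabla u|$, and the derivative of $F_i$ along it is $\langle\nabla F_i,\nabla u\rangle$, at almost every time. Since $F$ preserves speed, $T(\nabla u,\nabla u)=0$ a.e. The gradients of such functions $u$ generate the tangent module, and $T\ge0$. Hence $T=0$. \hfill$\square$

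\end{document}
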